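# Hodge moduli spaces for reductive groups in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the quasi-projective moduli space of semistable meromorphic $t$-connections on $G$-bundles over a family of curves, and prove semistable reduction, with no condition on the residue characteristics. In genus at least two, we show that the Harder–Narasimhan stratification is a $\Theta$-stratification exactly when no residue characteristic is a torsion prime of the root system. This determines the exact range of Behrend's conjecture and gives counterexamples in characteristics 3 and 5. We also prove that the Hodge–Hitchin morphism is projective away from the torsion primes of $G$.

## 1. Results

Let $S$ be a connected Noetherian scheme and $\pi:C\to S$ a smooth projective curve with geometrically connected fibres of genus $g$. Let $D$ be a relative effective Cartier divisor, possibly empty or nonreduced, and put $\mathcal L=\Omega^1_{C/S}(D)$. Let $G$ be a split reductive group with Lie algebra $\mathfrak g$.

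Write $\mathcal X_G\to\mathbb A^1_S$ for the stack $\mathrm{Hodge}^D_G$ of [HZ]. It classifies $G$-bundles $E$ with a $t$-connection $\nabla$, locally of the form $t\,d+a$ with $a\in\mathfrak g\otimes\mathcal L$. A parabolic reduction $E_P$ is *compatible* if the image of $a$ in $H^0(E_P(\mathfrak g/\mathfrak p)\otimes\mathcal L)$ vanishes. A geometric point is *semistable* if $\deg E_P(\chi)\le0$ for every compatible $E_P$ and every dominant character $\chi$ of $P$ trivial on the centre of $G$.

### Previously known results

For $\mathrm{GL}_n$, Langer [La] constructed the moduli space in all characteristics and proved properness of the Hodge–Hitchin morphism.

For general $G$, Fernandez Herrero and Zhang [HZ] obtained the moduli space, the $\Theta$-stratification, semistable reduction and properness. They assume that every positive residue characteristic satisfies $p>2h-2$, where $h$ is the Coxeter number. This means $p>4n-2$ for $\mathrm{Sp}_{2n}$ and $p\ge59$ for $E_8$. For bundles without a connection, moduli spaces and semistable reduction in small characteristic are treated in [GLSS] and [He2].

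Behrend [Be] conjectured that the canonical reduction of a $G$-bundle satisfies $H^0(E_P(\mathfrak g/\mathfrak p))=0$. Heinloth [He1] proved this in the following cases:

- types $A$ and $C$, for all $p$;
- types $B$, $D$ and $G_2$, for $p>2$;
- $F_4$ and $E_6$ for $p>7$, $E_7$ for $p>13$, and $E_8$ for $p>31$.

It is noted in [HZ, Remark 4.45] that these bounds also work for $t$-connections. In characteristic 2 there are counterexamples for $G_2$ [He1] and for $\mathrm{SO}_n$, $n\ge7$ [Pa].

### New results

**Theorem A.** *The following hold with no assumption on the residue characteristics.*

1. *The semistable locus $\mathcal X_G^{ss}$ is open. For each $d\in\pi_1(G)$, the stack $\mathcal X^{ss}_{G,d}$ is of finite type and has an adequate moduli space $M_{G,d}$, quasi-projective over $\mathbb A^1_S$.*
2. *Let $A$ be a discrete valuation ring (DVR), and let $x\in\mathcal X_G(A)$ have semistable generic fibre. After an extension of DVRs $A\subset A'$, finite on fraction fields, this generic fibre extends to a point of $\mathcal X_G^{ss}(A')$.*

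The *torsion primes of a root system* are those of its irreducible components:

| Type | Torsion primes |
|---|---|
| $A_n$, $C_n$ | none |
| $B_n\ (n\ge3)$, $D_n\ (n\ge4)$, $G_2$ | 2 |
| $F_4$, $E_6$, $E_7$ | 2, 3 |
| $E_8$ | 2, 3, 5 |

The *torsion primes of $G$* are these together with the primes dividing $|\pi_1(G_{\rm der})|$.

**Theorem B.** *The Harder–Narasimhan (HN) stratification of $\mathcal X_G$ is always a well-ordered weak $\Theta$-stratification. It is a $\Theta$-stratification if no residue characteristic of $S$ is a torsion prime of the root system. For $g\ge2$ this condition is also necessary.*

*Likewise, on a curve of genus at least two over an algebraically closed field, Behrend's conjecture holds for all $G$-bundles if and only if the characteristic is not a torsion prime of the root system.*

**Theorem C.** *Let $S$ be an $\mathbb F_p$-scheme. The Hodge–Hitchin morphism on $M_{G,d}$ exists for every $p$. It is projective if $p$ is not a torsion prime of $G$.*

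Example 7.1 shows that properness can fail at a torsion prime.

The construction in [HZ] requires the adjoint bundle of a semistable object to be semistable as a vector bundle with $t$-connection. This fails in small characteristic. We use only that these adjoint bundles form a bounded family.

## 2. Preliminaries

Throughout, $k$ is an algebraically closed field over $S$, and $K=k(C_k)$. By the theorem of Steinberg and Borel–Springer, bundles on $C_k$ under connected reductive groups are generically trivial. For a cocharacter $\lambda$, let $P_\lambda$ be the parabolic subgroup with nonnegative $\lambda$-weights.

We use the following known facts. None of them assumes $p>2h-2$.

**(F1)** The map $\mathcal X_G\to\mathrm{Bun}_G$ is affine of finite type. So is $\mathrm{Bun}_G\to\mathrm{Bun}_{\mathrm{SL}_n}$ for a closed embedding $G\subset\mathrm{SL}_n$ [HZ, Proposition 2.6 and proof of Lemma 2.19].

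**(F2)** Put $\Theta=[\mathbb A^1/\mathbb G_m]$. The Rees construction identifies $\mathrm{Filt}(\mathcal X_G)=\mathrm{Map}(\Theta,\mathcal X_G)$ with $\bigsqcup\mathcal X_{P_\lambda}$, over dominant cocharacters $\lambda$. For a quotient stack,
$$\mathrm{Filt}([R/\mathrm{GL}_N])=\bigsqcup[R_\lambda^+/P_\lambda],$$
where $R^+_\lambda$ is the attractor of $\lambda$. See [HL, §1.4] and [HZ, Propositions 4.31–4.32].

**(F3)** For $G$ adjoint, $\mathcal X=\mathcal X_G$ has a well-ordered weak $\Theta$-stratification with $\mathcal X_{\le0}=\mathcal X^{ss}$. Thus there are increasing open substacks $\mathcal X_{\le c}$ and open and closed substacks $\mathcal S_c\subset\mathrm{Filt}(\mathcal X_{\le c})$. The map $\mathcal S_c\to\mathcal X_{\le c}$ is finite and radicial, with image the complement of $\mathcal X_{<c}$.

The points of $\mathcal S_c$ are the HN reductions $E_P$. Their Levi quotients $(E_L,\nabla)$ are semistable. Their degrees, viewed as rational central cocharacters of $L$, are positive on the roots of the unipotent radical of $P$ [HZ, Propositions 4.41 and 4.43].

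By definition, this is a $\Theta$-stratification if the maps $\mathcal S_c\to\mathcal X_{\le c}$ are closed immersions.

**(F4)** First-order deformations of a compatible reduction $E_P$ are the sections of $E_P(\mathfrak g/\mathfrak p)$ killed by $\nabla$ [HZ, Proposition 3.10].

**(F5)** Let $\Gamma=\mathrm{GL}_N$ act on an affine scheme $X$ of finite type over an affine $S$. Let $X^{ss}$ be the union of the nonvanishing loci of functions satisfying $\theta(\gamma x)=\det(\gamma)^{-j}\theta(x)$ for some $j>0$. Then $[X^{ss}/\Gamma]$ has a quasi-projective adequate moduli space, the Proj of the ring of semi-invariants [Se; Al].

Put $|\lambda|=\langle\det,\lambda\rangle$. A point $x\in X(k)$ lies in $X^{ss}$ if and only if $|\lambda|\le0$ whenever $\lim_{z\to0}\lambda(z)x$ exists. In that case the limit lies in $X^{ss}$ exactly when $|\lambda|=0$ [Ki]. If an orbit closure in an affine $k$-scheme meets a closed invariant subset, then some one-parameter limit lies in that subset [Ke].

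**Passing to the adjoint group.** The variety $G/P$ and the module $\mathfrak g/\mathfrak p$ do not change when $G$ is replaced by $G_{\rm ad}$. Hence
$$\mathcal X_P=\mathcal X_{P/Z(G)}\times_{\mathcal X_{G_{\rm ad}}}\mathcal X_G,$$
and $\mathcal X_G^{ss}$ is the preimage of $\mathcal X^{ss}_{G_{\rm ad}}$. Rescale the cocharacters in (F3) so that they lift to $G_{\rm der}$, and pull back the strata. By (F2), this proves (F3) for every $G$, which is the first assertion of Theorem B.

## 3. The moduli space

### 3.1. Boundedness

**Lemma 3.1.** *There is an integer $b\ge0$, depending only on $G$, $g$ and $\deg D$, with the following property. If $(E,\nabla)\in\mathcal X_G(k)$ is semistable, then $E(\mathfrak g)$ is an iterated extension of line bundles with degrees in $[-b,b]$.*

*Proof.* Following Harder [Ha], choose a Borel reduction $E_B$ maximizing $\deg E_B(\mathfrak b)$. Put $x_\alpha=\deg E_B(\alpha)$ for each simple root $\alpha$.

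Reductions inside the minimal parabolic attached to $\alpha$ correspond to line subbundles $\mathcal N$ of a rank two bundle $\mathcal W$, and $x_\alpha=2\deg\mathcal N-\deg\mathcal W$. Twist so that $\deg\mathcal W\in\{2g-1,2g\}$. Riemann–Roch then gives an $\mathcal N$ of nonnegative degree. The sum of the positive roots other than $\alpha$ is a character of this parabolic, so maximality gives $x_\alpha\ge-2g$.

Put $c=2gh+\max(0,\deg\mathcal L)$ and suppose $x_\alpha>c$. Every positive root involving $\alpha$ then has degree greater than $\max(0,\deg\mathcal L)$. Let $P$ be the maximal parabolic attached to $\alpha$. The bundle $E_P(\mathfrak g/\mathfrak p)\otimes\mathcal L$ has no nonzero sections, so $E_P$ is compatible. Its nilradical bundle has positive degree, contradicting semistability.

Thus $|x_\alpha|\le c$ for all simple $\alpha$, and $b=hc$ works. ∎

### 3.2. Frames

Fix a closed embedding $G\subset\mathrm{SL}_n$ over $\mathbb Z$. Let $V$ be the vector bundle associated with $E$; its determinant is trivialized. Working Zariski locally, assume that $S$ is affine and that $C$ has a relative effective divisor $D_0$ of positive degree. For large $m$ put
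$$V(m)=V(mD_0),\qquad N=n(m\deg D_0+1-g),\qquad H=\mathcal O_S^N,\qquad\Gamma=\mathrm{GL}(H).$$

Let $R'$ be the stack of triples $(E,\nabla,\iota)$, where $H^1(V(m))=0$ on the fibres and $\iota:H\cong\pi_*V(m)$. Let $R\subset R'$ be the open locus where $V(m)$ is globally generated. Then $[R/\Gamma]$ is open in $\mathcal X_G$.

**Lemma 3.2.** *$R$ is a quasi-affine scheme of finite type over $S$.*

*Proof.* By (F1), $R$ is affine of finite type over the analogous space of framed $\mathrm{SL}_n$-bundles. That space is a $\mathbb G_m$-torsor over a locally closed subscheme of a Quot scheme. By the Plücker embedding, the map
$$\textstyle\bigwedge^nH\to\pi_*\mathcal O(nmD_0)$$
determines both the quotient $H\otimes\mathcal O_C\to V(m)$ and the trivialization of $\det V$. So this space has a finite type monomorphism to an affine scheme. It is quasi-affine by Zariski's main theorem. ∎

A sufficiently large finitely generated $\Gamma$-stable subalgebra of $\mathcal O(R)$ therefore gives an equivariant open immersion $R\subset\overline R$, with $\overline R$ affine of finite type.

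### 3.3. Admissible filtrations

Until §3.6, let $G$ be adjoint and nontrivial. Use the closed embedding $G\subset\mathrm{SL}(\mathfrak g)$ [Co, Proposition 5.3.5], so that $V=E(\mathfrak g)$.

The quotient $G\backslash\mathrm{GL}_n$ is affine of finite type over $\mathbb Z$ [Al, §9.4], with ring $\mathbb Z[\mathrm{Mat}_n]^G[\det^{-1}]$. Choose homogeneous invariants $f_0=\det,f_1,\dots,f_q$ of positive degrees $n_j$ which, together with $\det^{-1}$, generate this ring. Each defines a polynomial map $f_j:V^{\oplus n}\to\mathcal O_C$.

If the vectors of a basis are given weights, the *weight of a monomial* in the dual coordinates means the sum of the weights of the corresponding basis vectors.

Let $F^\bullet$ be a descending $\mathbb Z$-filtration of $V$ by subbundles on $C_k$. Call it *admissible* if:

- its $n$ weights sum to zero;
- in an adapted basis of $V_K$, every monomial occurring in an $f_j$ has weight at most zero;
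- it is preserved by $\nabla$.

Put $\deg F=\sum_i i\deg(F^i/F^{i+1})$.

**Lemma 3.3.** *The admissible filtrations are exactly those induced by maps $\Theta_k\to\mathcal X_G$ sending $1$ to $(E,\nabla)$. The pair is semistable if and only if $\deg F\le0$ for every admissible $F$.*

*Proof.* The first two conditions say that $\det^{-1}$ and the $f_j$ extend regularly to the Rees bundle $\bigoplus F^iz^{-i}$ on $C_k\times\mathbb A^1$. Evaluated on a local frame, these functions are the coordinates of the $G$-structure in $G\backslash\mathrm{GL}_n$. So the two conditions say that the $G$-structure extends, necessarily equivariantly. Equivalently, $F$ comes from a cocharacter $\lambda$ of $G$ and a reduction to $P=P_\lambda$.

The stabilizer of the filtration in $\mathfrak g$ is $\mathfrak p$, so the third condition is compatibility. Finally,
$$\deg F=\deg E_P\Big(\sum_{\alpha\text{ a root}}\langle\alpha,\lambda\rangle\alpha\Big).$$
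As $\lambda$ varies with $P_\lambda=P$, these characters give a dense set of rays in the dominant cone of $P$. ∎

### 3.4. The numerical criterion

The connection maps $V(m)$ to $V(m+1)\otimes\mathcal L$. Define
$$f_\nabla(v_1,\dots,v_n)=\det(\nabla v_1,v_2,\dots,v_n).$$
Restricting the $f_j$ and $f_\nabla$ to global sections gives a $\Gamma$-equivariant morphism $\tau:R'\to W$. Here $W$ is the total space of the vector bundle
$$\bigoplus_j\mathrm{Sym}^{n_j}\big((H^{\oplus n})^\vee\big)\otimes\pi_*\mathcal O(n_jmD_0)\ \oplus\ (H^\vee)^{\otimes n}\otimes\pi_*\mathcal L((nm+1)D_0).$$

**Proposition 3.4.** *For $m$ sufficiently large, the following hold for all $k$ and all $x=(E,\nabla,\iota)\in R'(k)$.*

1. *The pair $(E,\nabla)$ is semistable if and only if $\tau(x)\in W^{ss}$. Every semistable pair lies in $[R/\Gamma]$.*
2. *Suppose that $x$ is semistable, that $|\lambda|=0$, and that $\lim_{z\to0}\lambda(z)\tau(x)$ exists. Then $\lim_{z\to0}\lambda(z)x$ exists in $R$ and is semistable.*

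*Proof.* **Step 1: constants.** We reduce to finitely many weight vectors, an idea from Schmitt's work on decorated bundles [Sc].

Put $\bar n=\max n_j$. Let $\Xi_0$ be the finite set of linear forms on $\mathbb R^n$ with nonnegative integer coefficients of sum at most $\bar n$. The hyperplanes $\xi=\xi'$, for distinct $\xi,\xi'\in\Xi_0$, subdivide
$$\mathfrak C=\Big\{u_1\ge\dots\ge u_n,\ \sum u_l=0\Big\}$$
into finitely many pointed rational cones. Let $\mathcal P$ be the set of primitive integral generators of their rays, and put
$$\delta=nb\max_{\rho\in\mathcal P}(\rho_1-\rho_n).$$
Choose $m$ so that
$$m\deg D_0\ge b+2g,\qquad N/n>\delta+nb+g,\qquad N>\bar n\delta.\tag{1}$$
By Lemma 3.1, the first inequality puts every semistable pair in $[R/\Gamma]$.

A cocharacter $\lambda$ of $\Gamma_k$ is a grading $H=\bigoplus H_i$, and $|\lambda|=\sum i\dim H_i$. The limit of $\lambda(z)\tau(x)$ exists exactly when every monomial occurring in $\tau(x)$ has weight at most zero.

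For a full flag of subbundles $V_1\subset\dots\subset V_n=V$, put
$$e_l=h^0(V_l(m))-lN/n,\qquad e(u)=\sum_{l<n}(u_l-u_{l+1})e_l.$$
By Riemann–Roch, $e_l=\deg V_l+h^1(V_l(m))$.

**Step 2: unstable points.** Suppose $x$ is unstable. Choose an admissible $F$ of positive degree, with weight vector $u$, and refine it to a full flag. Choose $\lambda$ with $H_{\ge i}=H^0(F^i(m))$. Admissibility implies that the limit of $\lambda(z)\tau(x)$ exists. Summation by parts gives
$$|\lambda|=e(u)\ge\deg F>0.$$
Hence $\tau(x)\notin W^{ss}$.

**Step 3: the flag attached to $\lambda$.** From now on let $x$ be semistable, and suppose that the limit of $\lambda(z)\tau(x)$ exists.

Choose homogeneous $v_1,\dots,v_n\in H$, of weights $w_1\ge\dots\ge w_n$, forming a basis of $V_K$. Choose them greedily, so that those with $w_l\ge i$ span $K\cdot H_{\ge i}$. Let $V_l$ be the subbundle generically spanned by $v_1,\dots,v_l$, and $F^i$ the subbundle generically spanned by $H_{\ge i}$. Write $w_l=u_l-s$ with $u\in\mathfrak C$.

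Since $H_{\ge i}\subset H^0(F^i(m))$, summation by parts gives
$$|\lambda|\le-Ns+e(u),\tag{2}$$
with equality only if all these inclusions are equalities.

Write $\nabla v_i=\sum_l a_{li}v_l$. Let $\Xi\subset\Xi_0$ consist of:

- the weights of the monomials occurring in the $f_j$ in the basis $(v_l)$, viewed as linear forms in the weights of the basis;
- the forms $y\mapsto y_i-y_l+\sum_jy_j$, for all $i,l$ with $a_{li}\ne0$.

The forms of the second kind are weights of monomials occurring in $f_\nabla$, by Cramer's rule. Existence of the limit therefore gives $\xi(w)\le0$ for all $\xi\in\Xi$. The determinant contributes the form $\sum y_l$, so $s\ge0$.

Define $\nu=\max_{\xi\in\Xi}\xi$ on $\mathfrak C$. This function is nonnegative, is linear on each cone of the subdivision, and satisfies
$$\nu(u)\le\bar ns.\tag{3}$$
If $\rho\in\mathfrak C$ is integral and $\nu(\rho)=0$, then the flag $(V_l)$ with weights $\rho$ is admissible. Indeed, the condition on the $f_j$ holds by definition, and $a_{li}\ne0$ implies $\rho_l\ge\rho_i$.

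**Step 4: the inequality $e\le\delta\nu$.** Call $l$ *bad* if $H^1(V_l(m))\ne0$. By Lemma 3.1, $V_l$ is an iterated extension of $l$ line bundles of degree at most $b$. If $l$ is not bad, then $e_l=\deg V_l\le nb$.

If $l$ is bad, one of these line bundles has nonzero $H^1$ after twisting, and so has $h^0\le g$. Each of the others has $h^0\le b+N/n$ after twisting. By (1),
$$e_l\le g+nb-N/n<-\delta.$$

For $\rho\in\mathcal P$ we obtain the following.

- We always have $e(\rho)\le\delta$.
- If $\rho_l>\rho_{l+1}$ for some bad $l$, then $e(\rho)<0$.
- If there is no such $l$ and $\nu(\rho)=0$, then $e(\rho)$ is the degree of an admissible filtration. Hence $e(\rho)\le0$.

Since $\nu(\rho)$ is a nonnegative integer, $e(\rho)\le\delta\nu(\rho)$ in every case.

Write $u=\sum c_\rho\rho$ with $c_\rho>0$, inside one cone of the subdivision. Linearity gives $e(u)\le\delta\nu(u)$. Combining this with (1), (2) and (3),
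$$|\lambda|\le-Ns+e(u)\le-(N-\bar n\delta)s\le0.\tag{4}$$
Thus $\tau(x)\in W^{ss}$, which completes part 1.

**Step 5: equality.** Suppose $|\lambda|=0$. By (4), we have $s=0$, $e(u)=0$, and $H_{\ge i}=H^0(F^i(m))$ for all $i$. By (3), $\nu(u)=0$, so $F$ is admissible.

Every $\rho$ in the decomposition of $u$ has $\nu(\rho)=0$, hence $e(\rho)\le0$, hence $e(\rho)=0$. So $u$ has no jump at a bad index, and $H^1(F^i(m))=0$ for all $i$.

The Rees family of $F$ therefore has vanishing $H^1(V(m))$ on all fibres. Its module of sections is $\bigoplus H_{\ge i}z^{-i}$, which is framed by $\iota\circ\lambda(z)^{-1}$. This extends $z\mapsto\lambda(z)x$ to a map $\mathbb A^1\to R'$. Since $|\lambda|=0$, the limit maps into $W^{ss}$. By part 1, it is semistable and lies in $R$. ∎

### 3.5. Theorem A(1) for adjoint groups

Let $R^\circ=\tau^{-1}(W^{ss})\subset R$. By Proposition 3.4, $\mathcal X_G^{ss}=[R^\circ/\Gamma]$ is open and of finite type. Choose $\overline R$ so that $\tau$ extends to it. Then $R^\circ$ is open in $\overline R^{ss}$. Let $q:\overline R^{ss}\to\overline M$ be the quotient in (F5), and put $Z=\overline R^{ss}\setminus R^\circ$.

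We claim that $q(R^\circ)$ does not meet the closed set $q(Z)$. Otherwise the orbit closure of some $x\in R^\circ(k)$ meets $Z_k$. Apply (F5) in a saturated affine neighbourhood of $x$. It gives a $\lambda$ with $\lim\lambda(z)x\in Z_k$. Then $|\lambda|=0$, and the limit of $\lambda(z)\tau(x)$ exists. Proposition 3.4(2) puts the limit in $R^\circ$, a contradiction.

Thus $R^\circ=q^{-1}(M)$ for the open set $M=\overline M\setminus q(Z)$. This $M$ is a quasi-projective adequate moduli space for $\mathcal X_G^{ss}$.

Its polarization pulls back to a power of $(\det\pi_*V(m))^{-1}$. Since $\det V$ is trivial, that line bundle agrees with $\mathcal D=(\det R\pi_*V)^{-1}$ up to a line bundle from $S$.

By uniqueness of adequate moduli spaces, the spaces constructed over a finite open cover of $S$ glue. For sufficiently divisible $j$, the direct image of $\mathcal D^j$ on the glued space is invertible and relatively ample, since this holds locally on $S$. The function $t$ descends, and each degree $d$ gives an open and closed subscheme. This proves the adjoint case.

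### 3.6. Theorem A(1) in general

Let $Z_0\cong\prod\mu_{r_i}$ be the centre of $G_{\rm der}$, so that $\overline G=G/Z_0=G_{\rm ad}\times G_{\rm ab}$. We claim that $\mathrm{Bun}_G\to\mathrm{Bun}_{\overline G}$ is, smooth locally on the target, a $Z_0$-gerbe over a finite scheme.

Embed $Z_0$ in $T_1=\prod\mathbb G_m$ and put $G_1=(G\times T_1)/Z_0$. The map $\mathrm{Bun}_{G_1}\to\mathrm{Bun}_{\overline G}$ is smooth and surjective, because $H^2(C_k,\mathcal O)$ and $H^2(C_k,\mathbb G_m)$ vanish.

Given one lift of a $\overline G$-bundle to $G_1$, all other lifts are its twists by $T_1$-bundles. As $G=\ker(G_1\to T_1/Z_0)$, lifts to $G$ amount to $r_i$-th roots of certain line bundles. The stack of $r$-th roots is a $\mu_r$-gerbe over a fibre of the finite map $[r]:\mathrm{Pic}_{C/S}\to\mathrm{Pic}_{C/S}$. This proves the claim.

By (F1), the map $\mathcal X_G\to\mathcal X_{G_{\rm ad}}\times_{\mathrm{Bun}_{G_{\rm ad}}}\mathrm{Bun}_G$ is affine of finite type. Diagonalizable groups are linearly reductive. Hence
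$$\mathcal X^{ss}_{G,d}\to\mathcal X^{ss}_{G_{\rm ad}}\times_S\prod_i\mathrm{Pic}^{d_i}_{C/S}$$
is cohomologically affine of finite type, where $(d_i)$ is the degree of the induced $G_{\rm ab}$-bundle.

The composite map $f$ to $M_{G_{\rm ad}}\times_S\prod\mathrm{Pic}^{d_i}_{C/S}$ is therefore adequately affine. So $M_{G,d}=\underline{\mathrm{Spec}}\,f_*\mathcal O$ is an adequate moduli space. It is of finite type [Al, Theorem 6.3.3] and affine over a quasi-projective scheme. It is therefore quasi-projective. ∎

## 4. Semistable reduction

We prove Theorem A(2) by elementary modifications in the style of Langton, as in [He2] and [AHH, §6]. Our strata are only weak $\Theta$-strata, so the modification must be chosen optimally. Rees valuations provide this choice.

We first allow arbitrary extensions of DVRs. So assume that $S=\mathrm{Spec}\,A$, with algebraically closed residue field $k$ and uniformizer $\pi_A$. Suppose that $x_k$ lies in the stratum $c>0$. By well-ordering, it suffices to move the special fibre into $\mathcal X_{<c}$ without changing the generic fibre.

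**Coordinates.** In §3.2, choose $m$ so that the HN filtration of $x_k$ factors through $[R/\Gamma]$. Replace $R$ by the preimage of $\mathcal X_{\le c}$, which is still open in the affine scheme $\overline R$. Lift $x$ to $R(A)$ so that the filtration is given by a diagonal cocharacter $\lambda$. Put $y=\lim_{z\to0}\lambda(z)x_k\in R(k)$.

Choose generators $b_i$ of $\mathcal O(\overline R)$ with $b_i(\lambda(z)\,\cdot)=z^{w_i}b_i$. Let $Y\subset R_\lambda^+$ be the open and closed subscheme on which the filtration belongs to $\mathcal S_c$. It contains $x_k$ and $y$. It is open in the closed subscheme of $\overline R$ defined by the $b_i$ with $w_i<0$.

Let $U\subset\Gamma$ be the unipotent radical of $P_{-\lambda}$. By (F2), $U\times Y$ is open in $\mathcal S_c\times_{\mathcal X_{\le c}}R$. By (F3), the action map $U\times Y\to R$ is therefore injective on geometric points, and its image $UY$ is open in the stratum. This image is $\lambda$-stable.

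**An optimal frame.** Let $(\mathcal O,\mathfrak m)$ be the local ring of $U_A$ at the identity of the special fibre, and let $u\in U(\mathcal O)$ be the tautological point. Choose a positive common multiple $e$ of the nonzero $|w_i|$, and put
$$I=\big(b_i(ux)^{e/|w_i|}:w_i<0\big)\subset\mathfrak m.$$

The point $ux$ maps the local scheme $\mathrm{Spec}(\mathcal O/\sqrt I)$ into $Y$. Since the generic fibre of $x$ is semistable, this scheme lies in the special fibre. Injectivity of $U\times Y\to R$, applied to $(u^{-1},ux_k)$ and $(1,x_k)$, shows that it is a single point. So $I$ is $\mathfrak m$-primary.

For a local homomorphism $\phi:\mathcal O\to A'$ to a DVR with valuation $v$ and with $\phi(\pi_A)\ne0$, put
$$\epsilon(\phi)=v(\phi I)/v(\phi\pi_A).$$

This ratio attains a maximum. Indeed, $I$ has finitely many Rees valuations $v_j$. They are discrete and centred at $\mathfrak m$, and an element $f$ is integral over $I^l$ exactly when $v_j(f)\ge l\,v_j(I)$ for all $j$ [HS, §10.2]. Write $r/l=\max_jv_j(I)/v_j(\pi_A)$. Then $\pi_A^r$ is integral over $I^l$. Hence $\epsilon(\phi)\le r/l$ for every $\phi$, and one of the $v_j$ attains this bound.

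**The modification.** Choose $\phi$ maximizing $\epsilon$, and write $u\in U(A')$ for the corresponding point. Extend $A'$ so that its residue field $k'$ is algebraically closed and some $\varpi\in A'$ satisfies $e\,v(\varpi)=v(\phi I)$. Put
$$x'=\lambda(\varpi)ux.$$
By the definition of $I$, all $b_i(x')$ are integral. So $x'\in\overline R(A')$.

At the special point $x'_0$, the coordinates of positive weight vanish, and those of weight zero agree with the coordinates of $y$. Thus $\lim_{z\to\infty}\lambda(z)x_0'=y$. Since $R$ is open and invariant, $x'\in R(A')$.

Suppose that $x'_0$ still lies in the stratum $c$. The set $UY$ is open in that stratum, is $\lambda$-stable and contains $y$. So it contains $x'_0$. Choose $u_0\in U(A')$ such that $u_0x'$ reduces to a point of $Y$.

The element $u_1=\lambda(\varpi)^{-1}u_0\lambda(\varpi)$ lies in $U(A')$ and reduces to the identity. From $\lambda(\varpi)u_1ux=u_0x'$ we get
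$$v\big(b_i(u_1ux)\big)>|w_i|\,v(\varpi)\qquad\text{whenever }w_i<0.$$
So $u_1u$ gives a larger value of $\epsilon$, a contradiction. Therefore $x'_0\in\mathcal X_{<c}$, as required.

**Finiteness of the extension.** Work over the original ring $A$. In a smooth chart of $\mathcal X^{ss}_{G,d}$, the points isomorphic to the generic fibre of $x$ form a locally closed subset of the generic fibre. We have shown that its closure meets the special fibre. Some closed point of this subset then specializes to the special fibre. The Krull–Akizuki theorem gives the required $A'$. ∎

## 5. Rigidity away from torsion primes

A finite radicial morphism is a closed immersion if and only if it is unramified. By (F3) and (F4), the HN stratification is therefore a $\Theta$-stratification if and only if every geometric HN reduction satisfies
$$H^0(E_P(\mathfrak g/\mathfrak p))^{\nabla=0}=0.\tag{5}$$
For the zero Higgs field, (5) is Behrend's conjecture.

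We use the instability flag method of Ramanan and Ramanathan [RR]. Its difficulty is that $K$ is imperfect. We overcome this by separability of nilpotent orbits, in the spirit of [Mc].

In this section $G$ is adjoint over $k$, and $p=\operatorname{char}k\ge0$ is not a torsion prime of the root system. Let $\mathfrak g'$ be the Lie algebra of the simply connected cover, viewed as a $G$-module.

Let $\mu$ be a dominant cocharacter of a maximal torus $T$. Put $L=Z_G(\mu)$, and let $\mathfrak v\subset\mathfrak g'$ be the $\mu$-weight space of weight $j$. Assume either that $j\ne0$, or that $\mu=0$ and $j=0$. In the first case $\mathfrak v$ is also the weight space of $\mathfrak g$, and all its elements are nilpotent.

**Lemma 5.1.** *Let $s\in\mathfrak v\otimes K$ be nonzero and nilpotent. After translating $s$ by an element of $L(K)$, there are a cocharacter $\lambda$ of $T$ and an integer $r>0$ with the following properties. Put $Q=L\cap P_\lambda$.*

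1. *The element $s$ lies in $\mathfrak v_{\ge r}\otimes K$, the part of $\lambda$-weight at least $r$.*
2. *There is a homogeneous polynomial $f$ of positive degree on $\mathfrak v_{\ge r}$ with $f(s)\ne0$ and $f(qv)=\chi(q)f(v)$ for $q\in Q$. Here $\chi$ is a positive multiple of $(\lambda,\cdot)$, for a Weyl-invariant inner product.*
3. *If $t\,\partial s+a\cdot s=0$, where $t\in k$, $a\in\mathfrak l\otimes K$ and $\partial$ is a $k$-derivation of $K$, then $a\in\mathfrak q\otimes K$.*

*Proof.* **Unfolding.** If $p=2$, replace each factor of type $C_n$, $n\ge2$, by $\mathrm{PGL}_{2n}$. If $p=3$, replace each factor $G_2$ by the adjoint group of type $D_4$. Leave the other factors unchanged.

This gives $G\subset\widetilde G$ and a pinned automorphism $\sigma$ with $G(k)=\widetilde G(k)^\sigma$. The automorphism fixes $\mathfrak g'\subset\widetilde{\mathfrak g}'$ pointwise. Define $\widetilde L$ and $\widetilde{\mathfrak v}$ using $\mu$ and $j$.

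Each simple factor of $\widetilde G$ has type $A$ or is in very good characteristic. So $\widetilde G$ has finitely many nilpotent orbits in $\widetilde{\mathfrak g}'$, with smooth stabilizers [SS, I.5; Ja, §2]. For $\mathrm{PGL}_n$ acting on $\mathfrak{sl}_n$, smoothness holds for all $p$, because the stabilizer is the unit group of the commutant modulo scalars.

The same two properties hold for $\widetilde L$ acting on nilpotent elements $v\in\widetilde{\mathfrak v}$, by Richardson's argument. The stabilizer $\widetilde L_v=(\widetilde G_v)^\mu$ is smooth, being the fixed locus of a torus on a smooth scheme. Also,
$$T_v(\widetilde Gv\cap\widetilde{\mathfrak v})\subset\widetilde{\mathfrak g}v\cap\widetilde{\mathfrak v}=\widetilde{\mathfrak l}v.$$
So every $\widetilde L$-orbit in $\widetilde Gv\cap\widetilde{\mathfrak v}$ is open, and there are finitely many.

**The instability flag.** On a dense open subset of $C_k$, the element $s$ is thus a morphism to a single orbit $O=\widetilde Lv$. The vector $v$ is nonzero and unstable.

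Use an inner product invariant under $\sigma$ and the Weyl group. By Kempf [Ke], the primitive optimal cocharacters of $v$ define one parabolic $\widetilde Q\subset\widetilde L$ and are conjugate under it. Moreover $\widetilde L_v(k)\subset\widetilde Q(k)$. Choose $v$ in its orbit so that a dominant cocharacter $\lambda$ is optimal.

Since $\widetilde L_v$ is smooth, it lies in $\widetilde Q$ as a scheme. We obtain an equivariant morphism
$$\kappa:O=\widetilde L/\widetilde L_v\to\widetilde L/\widetilde Q,$$
which sends each vector to its Kempf parabolic.

The orbit $O$ contains $\sigma$-fixed points, so it is $\sigma$-stable. By uniqueness, $\sigma\lambda=\lambda$ and $\kappa$ commutes with $\sigma$. In particular, $\lambda$ is a cocharacter of $T$.

Every $\sigma$-fixed $k$-point of $\widetilde L/\widetilde Q$ lies in the closed subvariety $L/Q$. To see this, write it in its unique Bruhat form $u\dot w\widetilde Q$, with $w$ minimal in its coset and $\dot w$ the Tits representative. Then $\sigma$ fixes $w$, $\dot w$ and $u$.

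So $\kappa(s)\in(L/Q)(K)=L(K)/Q(K)$. After translation by $L(K)$, the map $\kappa\circ s$ is constant, equal to the base point $o$. Then $s$ takes its values in $\widetilde Qv$.

**The three properties.** Let $r>0$ be the lowest $\lambda$-weight of $v$. Property 1 follows.

By [RR, Proposition 1.12], some homogeneous polynomial of positive degree on $\widetilde{\mathfrak v}_r$ is nonzero at the leading term of $v$ and is semi-invariant for the Levi subgroup of $\widetilde Q$, with character a positive multiple of $(\lambda,\cdot)$. Pull it back to $\widetilde{\mathfrak v}_{\ge r}$ and restrict to $\mathfrak v_{\ge r}$. This gives property 2.

Finally, apply $d\kappa$ to the relation $t\,\partial s+a\cdot s=0$. Since $\kappa\circ s$ is constant, we get $a\cdot o=0$. Thus $a$ lies in $(\mathfrak l\cap\widetilde{\mathfrak q})\otimes K=\mathfrak q\otimes K$. ∎

**Proof of (5).** The assertion depends only on the adjoint bundle, so we may take $G$ adjoint. Let $d_L$ be the degree of the HN reduction, and let $\mu$ be an integral positive multiple of $d_L$. By (F3), $P=P_\mu$ and $L=Z_G(\mu)$.

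Suppose that (5) fails. Filter $\mathfrak g/\mathfrak p$ by $\mu$-weights and take the leading term of a nonzero horizontal section. This is a nonzero horizontal section $s$ of $E_L(\mathfrak v)$, for some weight $j<0$.

Trivialize $E_L$ generically and apply Lemma 5.1. The resulting generic $Q$-reduction extends to a reduction $E_Q$ over $C_k$. It is compatible by property 3. By properties 1 and 2, $f(s)$ is a nonzero section of $E_Q(\chi)$. Hence $\deg E_Q(\chi)\ge0$.

Over $\mathbb Q$, the character $\chi$ is the sum of a character of $L$ and a dominant character of $Q$ trivial on the connected centre of $L$. Semistability of $(E_L,\nabla)$ therefore gives
$$\deg E_Q(\chi)\le\langle\chi,d_L\rangle.$$
But $\langle\chi,\mu\rangle=j\deg f<0$, a contradiction. This proves the positive assertions of Theorem B. ∎

## 6. Counterexamples at every torsion prime

Let $g\ge2$, and let $p=\operatorname{char}k$ be a torsion prime of the root system of $G$. We construct a $G$-bundle violating Behrend's conjecture. With the zero Higgs field it violates (5), which completes Theorem B.

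For $p=2$ the construction is a variant of those in [He1] and [Pa]. The choice of parabolics for $p=3,5$ was suggested by the exceptional nilpotent centralizers in [Pr].

### 6.1. Six modules

The Dynkin diagram contains one of the subdiagrams listed below for the given $p$. Let $G_0$ be the simply connected group of that type. Let $L_0$ be the Levi subgroup obtained by deleting the long simple root $\alpha$, in Bourbaki's numbering. Let $\mathfrak g_{-1}\subset\mathrm{Lie}\,G_0$ be the sum of the root spaces in which $\alpha$ has coefficient $-1$.

| $p$ | Type | $\alpha$ | $\dim V_i$ | $\mathfrak g_{-1}$ |
|---|---|---|---|---|
| 2 | $D_4$ | $\alpha_2$ | 2, 2, 2 | $\mathrm{Hom}(V_1\otimes V_2\otimes V_3,\det V_1)$ |
| 2 | $B_3$ | $\alpha_2$ | 2, 2 | $\mathrm{Hom}(V_1\otimes\mathrm{Sym}^2V_2,\det V_1)$ |
| 2 | $G_2$ | $\alpha_2$ | 2 | $\mathrm{Hom}(\mathrm{Sym}^3V_1,\det V_1)$ |
| 3 | $E_6$ | $\alpha_4$ | 3, 3, 2 | $\mathrm{Hom}(V_1\otimes V_2,V_3)$ |
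| 3 | $F_4$ | $\alpha_2$ | 3, 2 | $\mathrm{Hom}(\mathrm{Sym}^2V_1,V_2)$ |
| 5 | $E_8$ | $\alpha_5$ | 5, 4 | $\mathrm{Hom}(\bigwedge^2V_1,\bigwedge^3V_2)$ |

We now define the $V_i$ and verify the table. Each component of the diagram of $L_0$ is a chain $\gamma_1,\dots,\gamma_{n-1}$ of type $A$. Number it so that the neighbour $\gamma_l$ of $\alpha$ has $l=n-1$, except that $l=3$ for the $A_4$ in $E_8$. Let $V_i$ be the $n$-dimensional $L_0$-module whose highest weight is the fundamental weight $\omega_{\gamma_1}$.

Pairing with the simple coroots shows that $\bigwedge^lV_i$ has highest weight $\omega_{\gamma_l}$ and that $\det V_i$ has weight $(n-l)\omega_\alpha$. The derived group of $L_0$ is $\prod\mathrm{SL}(V_i)$, and $\omega_\alpha$ generates the character group of $L_0$. Hence $L_0\subset\prod\mathrm{GL}(V_i)$ is defined by equality of the determinants, except in type $E_8$, where the condition is $\det V_1=(\det V_2)^2$.

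Expanding $-\alpha$ in fundamental weights shows that each listed module is the Weyl module of highest weight $-\alpha$. It has the same character as $\mathfrak g_{-1}$, because the latter is irreducible in characteristic zero.

Except in type $B_3$, the listed module is irreducible in characteristic $p$, so it is isomorphic to $\mathfrak g_{-1}$. For $G_2$, irreducibility follows from Steinberg's tensor product theorem. In type $B_3$, Chevalley's formulas show that divided powers of the commuting elements $e_{-\alpha_1},e_{-\alpha_3}$ send $e_{-\alpha}$ to all six root vectors, with coefficients $\pm1$. So the Weyl module surjects onto $\mathfrak g_{-1}$, and again they are isomorphic.

### 6.2. The bundles

Choose a curve $C_1$ whose relative Frobenius is $F:C_1\to C_k$. The direct image under $F$ of a line bundle is stable [LP, Proposition 1.2]. Put
$$\mathcal A=F_*\mathcal O_{C_1},\qquad\mathcal B=\mathcal A/\mathcal O_{C_k}.$$
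The bundle $\mathcal B$ is semistable, since it has a theta divisor [Ra, §4]. We have $\det\mathcal A=\det\mathcal B$. The slopes of $\mathcal A$ and $\mathcal B$ are $(p-1)(g-1)/p$ and $g-1$.

**For $p=2$,** take every $V_i$ to be $\mathcal A$. Here $\det\mathcal A=\mathcal B$. Multiplication followed by projection, $\mathrm{Sym}^3\mathcal A\to\mathcal A\to\mathcal B$, gives a nonzero section of $E_{L_0}(\mathfrak g_{-1})$ in all three cases.

**For $p=3$,** take the rank three bundles to be $\mathcal A$ and the rank two bundle to be $\mathcal B$. The map $\mathrm{Sym}^2\mathcal A\to\mathcal A\to\mathcal B$ gives a nonzero section in both cases.

**For $p=5$,** choose a theta characteristic $\vartheta$ on $C_1$. Put $\mathcal V=F_*\vartheta^{-1}$, which has slope $3(g-1)/5$. The Wronskian $u\wedge v\mapsto u\,dv-v\,du$ is independent of the local trivialization of $\vartheta$. It is linear over $\mathcal O_{C_k}$, because $d$ kills that subring. So it defines a map
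$$\textstyle\bigwedge^2\mathcal V\to F_*(\vartheta^{-2}\otimes\Omega^1_{C_1})=\mathcal A\to\mathcal B.$$
In a local coordinate $z$, the Wronskians of $(1,z)$ and $(1,z^2)$ have ratio $2z\notin K$. The image in $\mathcal A$ thus has rank at least two, and the composite is nonzero.

To meet the determinant condition, put
$$\mathcal N=(\det\mathcal V)^3\otimes(\det\mathcal B)^{-2},\qquad\mathcal V_1=\mathcal V\otimes\mathcal N,\qquad\mathcal W=\mathcal B\otimes\mathcal N^2.$$
Then $(\det\mathcal V_1)^3\cong(\det\mathcal W)^2$. Put $\mathcal M=\det\mathcal W\otimes(\det\mathcal V_1)^{-1}$ and $\mathcal V_2=\mathcal W^\vee\otimes\mathcal M$. We get
$$\det\mathcal V_1\cong\mathcal M^2,\qquad\det\mathcal V_2\cong\mathcal M,\qquad\textstyle\bigwedge^3\mathcal V_2\cong\mathcal W.$$
So $(\mathcal V_1,\mathcal V_2)$ is an $L_0$-bundle with $E_{L_0}(\mathfrak g_{-1})=\mathcal Hom(\bigwedge^2\mathcal V,\mathcal B)$.

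In all six cases, $E_{L_0}$ is semistable and $E_{L_0}(\mathfrak g_{-1})$ has a nonzero section. The slope of the latter bundle is
$$(g-1)-\frac{p+1}{p}(g-1)=-\frac{g-1}{p}<0.$$

### 6.3. Passing to $G$

Let $L\subset L_1\subset G$ be the standard Levi subgroups with the diagrams of $L_0$ and $G_0$. Let $P$ be the standard parabolic with Levi subgroup $L$.

Extend $E_{L_0}$ to $L$. Twist it by a bundle under the central torus of $L_1$ whose degree is very large on the simple roots outside $L_1$. This changes neither semistability nor the bundle associated with $\mathfrak g_{-1}$.

The degree of the resulting $E_L$ is positive on $\alpha$, by the slope computation, and on every other simple root outside $L$. By Behrend's uniqueness theorem [Be], $E_P=E_L\times^LP$ is the canonical reduction of $E_L\times^LG$. But $E_L(\mathfrak g_{-1})$ is a direct summand of $E_P(\mathfrak g/\mathfrak p)$, so $H^0(E_P(\mathfrak g/\mathfrak p))\ne0$. ∎

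## 7. The Hodge–Hitchin morphism

Let $S$ be an $\mathbb F_p$-scheme, and let $(C',\mathcal L')$ be the Frobenius twist of $(C,\mathcal L)$. Let $\mathcal H$ be the scheme of sections over $C'$ of the cone $\mathfrak g/\!/G$ twisted by $\mathcal L'$. It is affine of finite type over $S$. Let $\Psi\in H^0(E(\mathfrak g)\otimes\mathcal L^p)$ be the $p$-curvature [HZ, §5.1].

### Existence

We must show that $f(\Psi)$ descends to $C'$ for every homogeneous $f\in\mathbb F_p[\mathfrak g]^G$. By Cartier descent, it suffices to show that its derivative vanishes; compare [CZ]. This can be checked étale locally on the schematically dense open set $C\setminus D$. There we may write $\nabla=t\partial+a$, where $\partial$ is a coordinate derivation with $\partial^p=0$.

It suffices to treat the universal case. The coefficient ring is then the polynomial ring over $\mathbb F_p[t]$ in the coordinates of $a,\partial a,\dots,\partial^{p-1}a$. By Jacobson's formula, $\Psi=(t\partial+a)^p$ takes values in $\mathfrak g$. It commutes with $t\partial+a$, so $t\,\partial\Psi=-[a,\Psi]$. Invariance of $f$ gives
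$$t\,\partial f(\Psi)=-df_\Psi([a,\Psi])=0.$$
The universal ring is a domain, so $\partial f(\Psi)=0$.

We obtain a map $\mathcal X_G\to\mathcal H\times_S\mathbb A^1_S$. Its target is affine over $S$, so it induces
$$h_{\rm Hod}:M_{G,d}\to\mathcal H\times_S\mathbb A^1_S.$$

### Properness

Assume that $p$ is not a torsion prime of $G$. The action $(t,\nabla)\mapsto(zt,z\nabla)$ descends to $M_{G,d}$ and multiplies $\Psi$ by $z^p$. So $h_{\rm Hod}$ is equivariant for an action that contracts the target to its zero section.

We use [HZ, Proposition B.5]. It states that a separated equivariant morphism of finite type to such a target is proper if every geometric point of the source has a limit as $z\to0$, and the fibre over the fixed locus is proper.

Limits exist in $\mathcal X_G$, since $(E,z\nabla)$ is defined at $z=0$. By Theorem A(2) they exist in $M_{G,d}$.

It remains to check the valuative criterion for the zero fibre. Let $A$ be a DVR over $S$, and let $k$ be an algebraic closure of its fraction field. A $\mathrm{Frac}(A)$-point of the zero fibre lifts to a semistable Higgs bundle $x=(E,\varphi)$ over $k$.

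All invariants of positive degree vanish on $\Psi=\varphi^{[p]}$, so $\varphi$ is nilpotent. It therefore takes values in $\mathrm{Lie}\,G_{\rm der}$. This Lie algebra is $\mathfrak g'$, because $p\nmid|\pi_1(G_{\rm der})|$.

If $\varphi\ne0$, Lemma 5.1 with $\mu=0$ gives a weighted parabolic reduction in which $\varphi$ has positive weights. Its Rees family specializes $x$ to a pair $(E',0)$. A Borel reduction specializes this further to a pair induced from a $T$-bundle with zero Higgs field.

A $T$-bundle extends over some DVR dominating $A$. So in $\mathcal X_G\times_S\mathrm{Spec}\,A$, the point $x$ specializes to the special fibre. This specialization is realized by a DVR dominating $A$. By Theorem A(2), we may take its special fibre to be semistable.

Thus the original point of $M_{G,d}$ extends after an extension of DVRs. The zero fibre is therefore proper, and so is $h_{\rm Hod}$. It is projective by Theorem A(1). This proves Theorem C. ∎

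**Example 7.1.** Take $S=\mathrm{Spec}\,k$, $p=2$ and $G=\mathrm{PGL}_2$. Choose $D$ so large that some $a\in H^0(\mathcal L^2)$ has $da\ne0$.

A nilpotent Higgs field lifts locally to a matrix $\tilde\varphi$ of trace zero, and $\det(\tilde\varphi+c)=\det\tilde\varphi+c^2$. So $d\det\tilde\varphi$ defines a morphism from the reduced stack of nilpotent Higgs bundles to the vector space $H^0(\mathcal L^2\otimes\Omega^1_C)$.

On $\mathcal O\oplus\mathcal L^{-1}$, consider the fields $z\begin{pmatrix}0&a\\1&0\end{pmatrix}$ with $z\ne0$. They are nilpotent in $\mathfrak{pgl}_2$. They preserve no line, because $a$ is not a square, so they are semistable. The morphism takes the infinitely many values $z^2da$ on them.

The adequate moduli space of the semistable part of this reduced stack is finite over the zero fibre of $h_{\rm Hod}$. If that fibre were proper, the morphism would take only finitely many values in each degree. Hence $h_{\rm Hod}$ is not proper.
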